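# Minimum degree thresholds for transversals of arbitrary graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mathcal G=(G_1,\dots,G_h)$ be graphs on a common set of $n$ vertices. A copy of an $h$-edge graph $H$ is a $\mathcal G$-transversal if its edges can be taken one from each $G_i$. For many spanning graphs $H$, the minimum degree that forces $H$ in one graph is known to force a transversal too. We determine how the two thresholds are related for an arbitrary graph $H$ without isolated vertices. If minimum degree $(1-1/k)n$ forces $H$, and $H$ has average degree at most $d$, then minimum degree $(1-1/(CkL))n$ forces a transversal, where $L=1+\log d/\log(k\log d)$. This is best possible up to the absolute constant $C$ for all $k$ and $d$. In particular, there are bounded degree graphs whose ordinary threshold is arbitrarily close to $1/2$ and whose transversal threshold is arbitrarily close to $1$. We also determine the asymptotically tight transversal threshold for the class of all graphs of maximum degree $\Delta=o(n/\log n)$, even when the color of every edge is prescribed.

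## 1. Introduction

Many existence theorems have a colorful version, in which several objects satisfy the hypothesis and the conclusion must be assembled from one piece of each. A classical example is Bárány's form of Carathéodory's theorem [3]. For graphs, the question was formalized by Joos and Kim [16], following work of Aharoni, DeVos, González Hermosillo de la Maza, Montejano and Šámal [1].

**Definition 1.1.** Let $\mathcal G=(G_1,\dots,G_h)$ be graphs on a common vertex set $V$, and put $\delta(\mathcal G)=\min_i\delta(G_i)$. A graph $F$ on $V$ is a *$\mathcal G$-transversal* if there is a bijection $\lambda:E(F)\to[h]$ with $e\in E(G_{\lambda(e)})$ for every edge $e$ of $F$.

Let $H$ have $n$ vertices and $h$ edges. We say that $\delta$ *forces $H$* if every $n$-vertex graph of minimum degree at least $\delta n$ contains $H$. We say that $\delta$ *forces a transversal copy of $H$* if every collection $\mathcal G$ of $h$ graphs on $n$ vertices with $\delta(\mathcal G)\ge\delta n$ has a transversal isomorphic to $H$. The second property implies the first, and the central question is how far the converse holds; see the survey [25].

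The two thresholds agree, at least asymptotically, for Hamilton cycles [16], clique factors [10, 21], trees of maximum degree $o(n/\log n)$ [21] and powers of Hamilton cycles [14]. Such families are called *color-blind* [11, 14]. Chakraborti, Im, Kim and Liu [9] extended the bandwidth theorem of Böttcher, Schacht and Taraz [5] to transversals: $1-1/k+o(1)$ forces a transversal copy of every large $k$-colorable graph of bounded degree and sublinear bandwidth. In the other direction, Montgomery, Müyesser and Pehova [21] found $F$-factors whose threshold rises from below $1/2$ to $1/2$, and showed that nothing worse happens for $F$-factors.

All these results concern graphs that can be cut into small pieces, and they leave open whether the two thresholds are related in general. Our main theorem relates them with no assumption on bandwidth or maximum degree. For $k,d\ge3$ put
$$L(k,d)=1+\frac{\log d}{\log(k\log d)}.$$

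**Theorem 1.2.** *There is an absolute constant $C$ such that the following holds for every $k\ge3$, all $n\ge n_0(k)$ and every $d\ge3$. Let $H$ be an $n$-vertex graph with no isolated vertices and average degree at most $d$. If $1-\frac1k$ forces $H$, then $1-\frac1{CkL(k,d)}$ forces a transversal copy of $H$.*

Thus only a constant factor is lost when $d$ is polynomial in $k$. A graph forced by $1-1/k$ has at most $2kn\log n$ edges, since otherwise $G(n,1-\frac1{2k})$ typically avoids it. Hence the loss is $O(\log\log n/\log\log\log n)$ for every $H$.

One might expect that for bounded degree graphs nothing is lost above $1/2$. This is false, and the function $L$ is the correct one.

**Theorem 1.3.**

(a) *For every $\varepsilon>0$ there is $\Delta$ such that, for all large $n$, some $3$-colorable $n$-vertex graph $H$ with no isolated vertices and $\Delta(H)\le\Delta$ has the following property: $\frac12+\varepsilon$ forces $H$, but $1-\varepsilon$ does not force a transversal copy of $H$.*

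(b) *There is an absolute constant $c>0$ such that for all $k,d\ge3$ there is $\Delta$ with the following property. For all large $n$, some $n$-vertex graph $H$ with no isolated vertices, $\Delta(H)\le\Delta$ and average degree at most $d$ is forced by $1-\frac1k$, while $1-\frac1{ckL(k,d)}$ does not force a transversal copy of $H$.*

So a sharp transversal theorem cannot in general be deduced from its uncolored counterpart. We prove one directly for the class of all graphs of given maximum degree. For one host graph this is the subject of the conjecture of Bollobás and Eldridge [4] and Catlin [8], which predicts the threshold $1-1/(\Delta+1)$. Sauer and Spencer [24] obtained $1-1/(2\Delta)$, and Kaul, Kostochka and Yu [17] improved this for large degrees. Kun [18] announced an asymptotic solution for large degrees, and Lin and Yang [19] recently proved the conjecture for fixed $\Delta$ and large $n$.

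**Theorem 1.4.** *For every $\varepsilon>0$ there are $\alpha>0$ and $n_0$ such that the following holds for $n\ge n_0$ and $1\le\Delta\le\alpha n/\log n$. Let $H$ be an $n$-vertex graph with $h$ edges and $\Delta(H)\le\Delta$. Let $\mathcal G=(G_1,\dots,G_h)$ be graphs on an $n$-set $V$ with $\delta(\mathcal G)\ge(1-\frac{1-\varepsilon}{\Delta+1})n$. Then for every bijection $\lambda:E(H)\to[h]$ there is a bijection $\phi:V(H)\to V$ with $\phi(e)\in E(G_{\lambda(e)})$ for all $e\in E(H)$.*

Clique factors show that this is asymptotically tight. The point of Theorem 1.4 is the colors, and we claim no priority for the case of one host graph. The problem of prescribing $\lambda$ was posed by Bowtell, Morris, Pehova and Staden [6], who solved it asymptotically for Hamilton cycles. Heath, Hyde, Morrison and Ogden [15] treated powers of Hamilton cycles. For those particular graphs, their bounds are better than ours.

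## 2. Preliminaries

Logarithms are natural. We write $a\ll b$ to mean that $a$ is sufficiently small in terms of $b$, and we ignore rounding where it is immaterial. A vertex counts as its own non-neighbor, so $\delta(G)\ge(1-p)n$ says that each vertex has at most $pn$ non-neighbors. Indices of the graphs in $\mathcal G$ are called *colors*. A pair *has* color $c$ if it is an edge of $G_c$.

### 2.1 Probabilistic tools

**Lemma 2.1** (see [20]). *If $f$ is a function of independent variables, and changing the $i$th changes $f$ by at most $c_i$, then $\mathbb P[f\ge\mathbb Ef+t]\le\exp(-2t^2/\sum c_i^2)$. If $f$ is a function of a uniformly random permutation of $[n]$, and a transposition changes $f$ by at most $c$, then $\mathbb P[f\ge\mathbb Ef+t]\le\exp(-t^2/(2c^2n))$.*

**Lemma 2.2** (Freedman [13]). *Let $M_0,\dots,M_N$ be a martingale whose increments have absolute value at most $R$ and whose conditional variances always sum to at most $v$. Then $\mathbb P[|M_N-M_0|\ge t]\le2\exp(-t^2/(2v+2Rt))$.*

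We also use the standard Chernoff bounds for adapted sequences.

**Lemma 2.3.** *Let $Y_1,\dots,Y_N\in[0,B]$ be adapted to a filtration, and let $S$ be the sum of their conditional expectations given the past. If always $S\le\mu$, then $\mathbb P[\sum Y_i\ge2\mu]\le e^{-\mu/(3B)}$. If always $S\ge\mu$, then $\mathbb P[\sum Y_i\le\mu/2]\le e^{-\mu/(8B)}$.*

The next statement is the asymmetric local lemma [2], with weight $2\mathbb P[A]$ on each event $A$.

**Lemma 2.4.** *Consider events each determined by at most $D$ of $m$ independent variables. Suppose that, for each variable, the events involving it have total probability at most $\rho\le1/(4D)$. Then with probability at least $e^{-4\rho m}$ none of the events occurs.*

### 2.2 Concentrators

The following is Pinsker's argument [22].

**Lemma 2.5.** *Let $h\ge m\ge1$. There are sets $R_1,\dots,R_m\subseteq[h]$ of size at most $6h/m$ with the following property. For every $B\subseteq[h]$ with $|B|\le m^2/(20h)$, there is an injection $s:B\to[m]$ such that $c\in R_{s(c)}$ for all $c\in B$.*

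*Proof.* Take three independent uniformly random injections $[h]\to[m]\times[\lceil h/m\rceil]$. Put $c$ in $R_s$ if one of its images has first coordinate $s$. If Hall's condition fails, then for some $j\le m^2/(20h)$ there are $j$ colors all of whose images have first coordinate in one $j$-subset of $[m]$. This has probability at most
$$\sum_j\binom hj\binom mj\Big(\frac jm\Big)^{3j}\le\sum_{j\ge1}\Big(\frac{e^2}{20}\Big)^j<1.\qquad\square$$

## 3. Proof sketch

For Theorem 1.2 we know nothing about $H$ except that it embeds in every sufficiently dense graph. We therefore design one graph $G$ such that every copy of $H$ in $G$ can be rearranged into a transversal.

**Step 1. Build the host.** Split $V$ into about $10k$ parts, the parts into groups of size about $L$, and the groups into blocks of constant size. Define $G$ so that a copy of $H$ survives when we permute the groups of one part and the blocks of all other parts.

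**Step 2. Permute at random.** The blocks make most colors appear on a constant fraction of the edges. The groups make all but a polynomially small fraction of the colors appear on $\Omega(h/k)$ edges.

**Step 3. Place the remaining colors.** Every color is reserved in advance at some groups, following a concentrator. This lets us place the exceptional colors by swaps. Hall's theorem then finishes the proof.

The graph for Theorem 1.3 has a tiny *kernel* carrying almost all edges, and many *petals*, each joined to many kernel vertices. In a blow-up of a projective-plane-like structure, there is room for the petals only if nearly all of the kernel lies in few clusters. This is harmless in one graph. In a collection, some colors may be absent from those clusters.

For Theorem 1.4 we embed the vertices in random order, each choosing its image according to a system of weights. The number of earlier neighbors of a vertex is then uniformly distributed, as in the Caro–Wei bound (see [2]). Brouwer's theorem provides weights under which no position is overused, and the uniform distribution implies that almost every position is used. A related fractional bound of $\Delta+1$ for list packing appears in [7]. We finish by absorption, in the spirit of Rödl, Ruciński and Szemerédi [23].

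## 4. Grouping Lemma

In this section and the next, $H,k,d$ are as in Theorem 1.2, $h=e(H)$ and $L=L(k,d)$. As $L$ increases with $d$, we may assume $d\le n$. Put
$$g=80\lceil L\rceil,\quad p=\frac1{10^4gk},\quad r=\lceil10k\rceil,\quad b=20r,\quad m=\Big\lfloor\frac n{grb}\Big\rfloor.$$
Then $1/p\le2\cdot10^6kL=O_k(\log n)$. So it suffices to find a transversal in any collection $\mathcal G$ of $h$ graphs with $\delta(\mathcal G)\ge(1-p)n$. We have
$$h/m\le d/p^2\qquad\text{and}\qquad p^{g/10}\le p^5/d^2.\tag{4.1}$$
The first inequality follows from $h\le dn/2$. For the second, put $y=k\log d$. Then $1/p\ge10^4y/\log y\ge y^{2/3}$ and $g/10-5\ge3L$, so $p^{5-g/10}\ge y^{2L}\ge d^2$.

Since $h\ge n/2\ge m$, we may fix sets $R_1,\dots,R_m$ as in Lemma 2.5. Give each *label* $(i,j,s)\in[r]\times[b]\times[m]$ a size, either $g$ or $g+1$, so that the sizes sum to $n$. A *group* is a label together with a tuple of distinct vertices of the corresponding size. We cut each group into $g/80$ consecutive *blocks* of size $80$ or $81$.

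A color $c$ *fails* at $(A,v)$ if more than half of the vertices of $A$ are non-neighbors of $v$ in $G_c$. A vertex $v$ is *bad* for a group $A$ with label $(i,j,s)$ if one of the following holds.

- More than $p^{10}h$ colors fail at $(A',v)$ for some block $A'$ of $A$.
- More than $p^{g/8}h$ colors fail at $(A,v)$.
- Some color in $R_s$ fails at $(A,v)$.

A group is *typical* if at most $p^4n$ vertices are bad for it.

**Lemma 4.1** (Grouping Lemma). *The set $V$ can be partitioned into typical groups, one for each label, so that every vertex is bad for at most a $p^2$ fraction of the groups.*

*Proof.* Let $A$ be a uniformly random tuple of $a\ge80$ distinct vertices, possibly with one entry prescribed. If $c$ fails at $(A,v)$, then at least $\lfloor a/2\rfloor$ of the random entries are non-neighbors of $v$ in $G_c$. This has probability at most $2^a(2p)^{\lfloor a/2\rfloor}\le p^{a/4}$. By Markov's inequality and (4.1), a given vertex is therefore bad for a random group with a given label with probability at most
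$$\frac g{80}p^{10}+p^{g/8}+\frac{6d}{p^2}p^{g/4}\le p^8.$$
Hence such a group is atypical with probability at most $p^4$, even if one entry is prescribed.

Distribute $V$ among the labels uniformly at random. A transposition changes each of the counts below by at most $2(g+1)$. By Lemma 2.1, there is an outcome with the following properties.

1. At most a $2p^4$ fraction of the groups are atypical.
2. Every vertex is bad for at most a $2p^8$ fraction of the groups.
3. For every $u$, there are at most $2p^4n$ vertices $u'$ outside the group of $u$ such that replacing $u'$ by $u$ in the group of $u'$ gives an atypical group.

We repair the atypical groups one at a time. Each repair will alter at most $g+2$ groups. Call a group *spoiled* if it was atypical initially or has been altered. At all times, at most a $2(g+2)p^4$ fraction of the groups are spoiled.

To repair $(u_1,\dots,u_a)$, choose a uniformly random tuple $(u_1',\dots,u_a')$ of distinct vertices. We require that it is typical with the label in question, that its entries lie in distinct unspoiled groups, and that each of these groups stays typical when $u_j'$ is replaced by $u_j$. These requirements fail with probability at most
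$$p^4+(g+1)^3/n+4(g+1)(g+2)p^4+2(g+1)p^4<1.$$
Take such a tuple and exchange $u_j$ with $u_j'$ for every $j$. At the end all groups are typical, and every vertex is bad for at most a $2p^8+2(g+2)p^4\le p^2$ fraction of them. $\square$

## 5. Proof of Theorem 1.2

Fix a partition as in Lemma 4.1. The groups with first label coordinate $i$ form *part $i$*, and those with first two coordinates $(i,j)$ form *class $(i,j)$*. Call a pair of vertices *rich* if it has at least $0.9h$ colors. Each vertex lies in at most $10pn$ pairs that are not rich.

**Step 1. Build the host.** Let $G$ be the graph on $V$ in which $uv$ is an edge if the following hold.

(A1) The vertices $u$ and $v$ lie in different parts.

(A2) All pairs between the group of $u$ and the block of $v$ are rich, and likewise with $u$ and $v$ exchanged.

(A3) No vertex of either group is bad for the other group.

For fixed $u$, these conditions exclude at most $2n/r$, $1620(g+1)pn$ and $(g+1)(p^4+2p^2)n$ vertices $v$, respectively. Each of these numbers is at most $n/(5k)$. So $\delta(G)\ge(1-1/k)n$, and we may identify $H$ with a spanning subgraph of $G$.

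Call a group *heavy* if the $H$-degrees of its vertices sum to more than $h^{2/3}$, and *light* otherwise. There are at most $2h^{1/3}$ heavy groups, so at most $4(g+1)^2h^{2/3}\le h/20$ edges of $H$ have both ends in heavy groups. For every other edge, choose an end in a light group as its *tail*. Choose a part $i$ such that the set $E_i$ of edges with tail in part $i$ satisfies $|E_i|\ge h/(2r)$.

The *cells* are the groups in part $i$ and the blocks outside part $i$. A *rearrangement* is a permutation $\pi$ of $V$ that maps every cell to itself. By (A1) and (A2), all edges of $\pi(H)$ are rich, for every rearrangement $\pi$.

**Step 2. Permute at random.** Permute each cell contained in a light group uniformly at random, independently, and fix all other vertices. Let $\pi$ be the resulting rearrangement.

Let $e=uv$ have tail $u$, and let $A$ be the cell of $u$. Say that a color is *lost on $e$* if it fails at $(A,v')$ for some $v'$ in the group of $v$. By (A3), at most $(g+1)p^{10}h\le p^8h$ colors are lost on $e$. If $e\in E_i$, then $A$ is a group, and at most $(g+1)p^{g/8}h\le p^{g/10}h$ colors are lost on $e$. If $c$ is not lost on $e$, then $\pi(e)$ has color $c$ with probability at least $1/2$, because $\pi(u)$ is uniform on $A$ and independent of $\pi(v)$.

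Let $X_c$ be the number of edges of $\pi(H)$ that have color $c$. All but $4p^8h$ colors are lost on at most $h/4$ edges, and these satisfy $\mathbb EX_c\ge0.35h$. All but $2p^{g/10}h$ colors are lost on at most half of $E_i$, and these satisfy $\mathbb EX_c\ge h/(8r)$.

Changing the permutation of one cell changes $X_c$ by at most the degree sum of that cell. The squares of these sums add up to at most $2h^{5/3}$. By Lemma 2.1 and a union bound, we can fix $\pi$ so that the following hold.

(B1) All but $4p^8h$ colors satisfy $X_c\ge h/4$.

(B2) All colors outside a set $B$ with $|B|\le2p^{g/10}h$ satisfy $X_c\ge h/(10r)$.

**Step 3. Place the colors in $B$.** Part $i$ is independent in $H$, so some class $(i,j)$ meets at most $h/b=h/(20r)$ edges of $H$. By (4.1) we have $|B|\le m^2/(20h)$. Take an injection $s:B\to[m]$ as in Lemma 2.5.

For $c\in B$, let $A_c$ be the group with label $(i,j,s(c))$. Choose $u\in A_c$ and a neighbor $v$ of $u$ in $H$. The vertex $\pi(v)$ lies in the group of $v$, so it is not bad for $A_c$ by (A3). As $c\in R_{s(c)}$, some $u'\in A_c$ is adjacent to $\pi(v)$ in $G_c$. Modify $\pi$ by a transposition inside $A_c$ so that $u$ is sent to $u'$.

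These modifications take place in distinct groups of part $i$ and move nothing outside that part. So we obtain a rearrangement $\pi'$ such that the colors in $B$ appear on distinct edges of $\pi'(H)$. Moreover, at most $h/(20r)$ edges have changed.

**Step 4. Check Hall's condition.** For a nonempty set $S$ of colors, let $N(S)$ be the set of edges of $\pi'(H)$ having a color in $S$.

- If $S\subseteq B$, then $|N(S)|\ge|S|$ by Step 3.
- If $S\not\subseteq B$ and $|S|\le h/(20r)$, then $|N(S)|\ge h/(20r)$ by (B2).
- If $h/(20r)<|S|\le h/10$, then $|S|>4p^8h$, so $|N(S)|\ge h/4-h/(20r)\ge h/10$ by (B1).
- If $|S|>h/10$, then $|N(S)|=h$, since all edges are rich.

Thus the colors can be matched to the edges, and $\pi'(H)$ is a $\mathcal G$-transversal. $\square$

## 6. Proof of Theorem 1.3

Both parts follow from one construction.

**Lemma 6.1.** *Let $\ell$ be a prime and $g\in[\ell^2]$. Put $\beta=g/(\ell+g)$ and let $0<q<\beta/2$. There is $\Delta$ such that, for all large $n$, some $3$-colorable $n$-vertex graph $H$ with no isolated vertices, $\Delta(H)\le\Delta$ and average degree at most $\ell^{20g}$ has the following property: $1-q$ forces $H$, but $1-(\ell+g+1)/\ell^2$ does not force a transversal copy of $H$.*

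*Proof.* Put
$$N=\ell^2,\quad T=N^g,\quad\theta=\frac1{8NT},\quad D=40N^3T,$$
$$\sigma=1-2q,\quad\varepsilon=\frac{\beta-2q}{10},\quad\xi=\varepsilon\sigma^{D+5},\quad\tau=\frac{\varepsilon\xi}{10}.$$
Let $s$ be a large integer in terms of these constants. Constants implicit in $O(\cdot)$ do not depend on $s$. Put $\gamma=\sigma^{3s/2}$, $t=\lceil17TD/\gamma\rceil$ and $m=D\lfloor\gamma n/(2tD)\rfloor$.

**Step 1. Construct $H$.** The *kernel* $K$ is the vertex set of $m$ disjoint copies of $K_{t,t}$, called *bicliques*. Divide the bicliques equally into $D$ layers $K^1,\dots,K^D$. Add an independent set $P$ of $\lceil(1-\beta)n\rceil$ *petals*, and put a path on the remaining vertices.

Each petal receives one neighbor in each layer, as follows. For each $j$ independently, take a uniformly random injection $P\to K^j\times[\lceil|P|/|K^j|\rceil]$ and join each petal to the first coordinate of its image.

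Let $Y\subseteq K$ have size at least $\theta|K|$, and let $P'\subseteq P$ have size at least $n/(5N^2)$. There is no edge between $P'$ and $Y$ with probability at most
$$\prod_j\Big(1-\frac{|Y\cap K^j|}{|K^j|}\Big)^{|P'|}\le e^{-\theta D|P'|}\le e^{-n}.$$
There are at most $2^n$ pairs $(Y,P')$. So we can fix $H$ such that
$$\text{if }Y\subseteq K\text{ and }|Y|\ge\theta|K|,\text{ then fewer than }n/(5N^2)\text{ petals have no neighbor in }Y.\tag{6.1}$$

The graph $H$ is $3$-colorable and has no isolated vertices, and its maximum degree is bounded independently of $n$. Each biclique is adjacent to at most $2Dn/m$ petals. The kernel spans $t|K|/2\in[8TDn,9TDn]$ edges, and there are at most $2Dn$ other edges. Hence the average degree is at most $22TD=880\ell^{4g+6}\le\ell^{20g}$.

**Step 2. A collection with no transversal.** Partition $V$ equitably into $N$ clusters indexed by $\mathbb F_\ell^2$. Call $(a,b)$ and $(a',b')$ *related* if $b+b'=aa'$. Each cluster is related to $\ell$ clusters, possibly including itself. At most one cluster is related to two given distinct clusters. By the Cauchy–Schwarz inequality, any $g+1$ clusters are together related to at least $(g+1)N/(\ell+g)\ge\beta N+\frac12$ clusters.

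For each $g$-tuple $S$ of clusters, obtain $G_S$ from the complete graph by deleting all pairs between related clusters and all pairs inside the union of the clusters in $S$. Then $\delta(G_S)\ge(1-(\ell+g+1)/N)n$. Let $\mathcal G$ consist of $h=e(H)$ such graphs, with each of the $T$ tuples used at least $\lfloor h/T\rfloor$ times.

Suppose that $\mathcal G$ has a transversal copy of $H$. Call a cluster *usable* if the clusters related to it contain fewer than $\theta|K|$ kernel vertices in total. No edge joins related clusters. So by (6.1), a cluster that is not usable contains fewer than $n/(5N^2)$ petals. It follows that at least $(1-\beta)N-\frac14$ clusters are usable. By the first paragraph of this step, at most $g$ clusters are related to no usable cluster. Let $S$ be a $g$-tuple containing all of them.

Every kernel vertex outside the clusters of $S$ lies in a cluster related to a usable one. So there are at most $N\theta|K|$ such vertices. The number of edges of our copy that belong to $G_S$ is therefore at most
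$$tN\theta|K|+2Dn\le\frac h{4T}+\frac h{4T}<\Big\lfloor\frac hT\Big\rfloor.$$
This is a contradiction.

**Step 3. Find room for the kernel in one graph.** Now let $G$ be any graph on $V$ with $\delta(G)\ge(1-q)n$. Let $t'$ be a constant that is large in terms of $s$ and $t$. By the Kővári–Sós–Turán theorem, $G$ has disjoint copies of $K_{t',t'}$ covering between $\xi n/4$ and $\xi n/2$ vertices. Let $M$ consist of a perfect matching from each copy. A *tile* is a set of $t$ edges of $M$ from one copy, so every tile spans a $K_{t,t}$.

For an edge $a\in M$, or a tuple $a$ of such edges, let $N(a)$ be the common neighborhood in $G$ of all their ends. For a single edge, $|N(a)|\ge\sigma n$.

**Claim 6.2.** *There is a set $U\subseteq M$, partitioned into tiles, such that $n/|U|=O(\sigma^{-s})$ and a uniformly random $\mathbf a\in U^D$ satisfies the following.*

(i) $\mathbb P[|N(\mathbf a)|<\xi n]=O(\sigma^{4s})$.

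(ii) *For every $B\subseteq V$ with $|B|\ge(2q+2\varepsilon)n$, we have $\mathbb P[|N(\mathbf a)\cap B|<\varepsilon^{D+1}n]\le\tau$.*

*Proof of claim.* We start with dependent random choice (see [12]). Choose $s$ vertices independently and uniformly, and let $U_0$ consist of those $a\in M$ for which $N(a)$ contains all of them. Let $X$ count the tuples $\mathbf a\in U_0^D$ with $|N(\mathbf a)|<\xi n$. Then $\mathbb E|U_0|\ge\sigma^s|M|$ and $\mathbb EX\le\xi^s|M|^D$. So for some outcome,
$$\frac{|U_0|}{|M|}-\frac{\sigma^sX}{2\xi^s|M|^D}\ge\frac{\sigma^s}2.$$
For this outcome, $|U_0|\ge\sigma^s|M|/2$ and $X\le2\sigma^{(D+4)s}|M|^D$.

Begin with $U_1=U_0$ and $Y=\varnothing$. Suppose there are sets $Y'\subseteq V\setminus Y$ and $U'\subseteq U_1$, with $|Y'|\ge\varepsilon^{D+1}n$ and $|U'|\ge\tau|U_1|/(2D)$, such that $|N(a)\cap Y'|\le\varepsilon|Y'|$ for all $a\in U'$. Then replace $U_1$ by $U'$ and $Y$ by $Y\cup Y'$, and repeat. This stops within $\varepsilon^{-D-1}$ steps, so $|U_0|/|U_1|=O(1)$. Throughout, $|N(a)\cap Y|\le\varepsilon|Y|$ for all $a\in U_1$, and hence $|Y|\le(2q+\varepsilon)n$.

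Discard fewer than $t$ elements of $U_1$ from each copy of $K_{t',t'}$ to obtain a disjoint union $U$ of tiles. As $t'$ is large, $|U|\ge|U_1|/2$. The bound on $|U|$ and (i) follow.

For (ii), note that $|B\setminus Y|\ge\varepsilon n$. Intersect this set with $N(a_1),\dots,N(a_D)$ in turn. By the stopping rule, each step keeps at least an $\varepsilon$ fraction with conditional probability at least $1-\tau/D$. $\square$

Call a tuple $\mathbf a$ *poor* if $|N(\mathbf a)|<\xi n$. Select each vertex of $V\setminus V(M)$ with probability $\varepsilon/2$. By Chernoff's bound, we obtain a set $R$ with $|R|\le\varepsilon n$ such that $|N(\mathbf a)\cap R|\ge2\tau n$ for every $\mathbf a\in U^D$ that is not poor. Put $V'=V\setminus(R\cup V(M))$.

**Step 4. Embed $H$.** For each biclique independently, choose a uniformly random tile of $U$. Map the biclique onto the tile, respecting sides, so that a fixed perfect matching of the biclique goes to the edges of the tile in a uniformly random order. The $D$ neighbors of a petal $x$ lie in distinct bicliques. They therefore determine a uniformly random tuple $\mathbf a_x\in U^D$, and $x$ may be placed anywhere in $N(\mathbf a_x)$.

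Order the petals and the vertices of $V'$. Let each petal $x$ in turn take the first free vertex of $N(\mathbf a_x)\cap V'$, and say that $x$ *fails* if there is none. By induction along the process, omitting one petal either preserves the final free set or enlarges it by one vertex.

For a petal $x$, omit all petals adjacent to a biclique to which $x$ is adjacent, and let $B_x$ be the resulting free set. At most $2D^2n/m$ petals are omitted, a number bounded independently of $n$. The set $B_x$ is independent of $\mathbf a_x$, and
$$|B_x|\ge|V'|-|P|\ge(2q+2\varepsilon)n.$$
If $x$ fails in the original process, then $|N(\mathbf a_x)\cap B_x|\le2D^2n/m$. By Claim 6.2(ii), $x$ fails with probability at most $\tau$.

Changing the choice for one biclique changes the number of failures by at most $2Dn/m$. By Lemma 2.1, there are more than $2\tau n$ failures with probability at most $\exp(-\tau^2m/(2D^2))$.

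Next consider the events that two given bicliques choose the same tile, and the events that a given tuple $\mathbf a_x$ is poor. Since $n/m=O(\gamma^{-2})=O(\sigma^{-3s})$, the events involving one biclique have total probability at most
$$\rho=\frac{mt}{|U|}+\frac{2Dn}m\cdot O(\sigma^{4s})=O(\sigma^{s/2}).$$
By Lemma 2.4, none of these events occurs with probability at least $e^{-4\rho m}$. For large $s$, this exceeds $\exp(-\tau^2m/(2D^2))$.

So there is an outcome in which the kernel is embedded, no tuple $\mathbf a_x$ is poor, and at most $2\tau n$ petals fail. Place the failed petals greedily in $R$. At least $(\beta-2\varepsilon)n\ge2qn$ vertices remain unused. By Dirac's theorem they span a path, which completes the embedding. $\square$

*Proof of Theorem 1.3.* For (a), we may assume $\varepsilon<1/2$. Apply Lemma 6.1 with $\ell$ a large prime, $g=\lceil\ell/\varepsilon\rceil$ and $q=\frac12-\varepsilon$.

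For (b), put $c=1/3200$ and $L=L(k,d)$. If $L<1000$, let $H$ be the disjoint union of $K_{\lfloor k\rfloor}$ and a path. By the theorems of Turán and Dirac, $1-1/k$ forces $H$. The balanced complete $(\lfloor k\rfloor-1)$-partite graph shows that $1-3/k$ does not, and $ckL\le k/3$.

If $L\ge1000$, put $g=\lfloor(L-1)/20\rfloor\ge L/25$ and choose a prime $\ell\in[gk/16,gk/8]$. Then $g\le6\ell\le\ell^2$ and $g/(\ell+g)>2/k$. Also $\ell\le k\log d$, so $\ell^{20g}\le d$. Finally,
$$\frac{\ell+g+1}{\ell^2}\le\frac8\ell\le\frac1{ckL}.$$
Apply Lemma 6.1 with $q=1/k$. $\square$

## 7. Random embedding with prescribed marginals

From now on, $H,\mathcal G,\lambda,\Delta,\varepsilon$ are as in Theorem 1.4, with $\varepsilon<1/2$. Put $X=V(H)$ and $D=(1-\varepsilon)n/(\Delta+1)$. Elements of $X\times V$ are called *pairs*. The set $\{x\}\times V$ is *row $x$*, and $X\times\{v\}$ is *column $v$*.

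Pairs $(x,u)$ and $(y,v)$ *conflict* if $xy\in E(H)$ and $uv\notin E(G_{\lambda(xy)})$. A pair conflicts with at most $D$ pairs in each row, and with pairs in at most $\Delta$ rows. Let $\omega_v(a)$ be the number of pairs in column $v$ that conflict with $a$. Then
$$\omega_v(a)\le\Delta,\qquad\sum_u\omega_v(x,u)\le n,\qquad\sum_v\omega_v(a)\le n.\tag{7.1}$$

Two pairs *block* each other if they conflict, share a row or share a column. Each pair blocks at most $3n$ pairs, itself included. A *partial embedding* is a set of pairs in which no two distinct members block each other. We seek one of size $n$.

A pair is *safe* for a set $S$ of pairs if it conflicts with no member of $S$. It is *open* for $S$ if it is blocked by no member of $S$. A vertex $v\in V$ is *covered* by $S$ if $S$ meets column $v$.

A real function $f$ on sets of pairs is *$w$-Lipschitz* if $|f(S\cup\{a\})-f(S)|\le w(a)$ for all $S$ and $a$. It is *$B$-smooth* if this holds for some $w$ with values in $[0,B]$ and $\sum_aw(a)\le n^2$.

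**Lemma 7.1.** *Suppose $1/n\ll\alpha\ll\eta\ll\varepsilon$. Let $X'\subseteq X$ and $V'\subseteq V$. Let $p:X\times V\to[0,3/n]$ be doubly stochastic on $X'\times V'$ and zero elsewhere. Suppose that for every $x\in X'$ and every pair $a$, the pairs in row $x$ that conflict with $a$ have total $p$-weight at most*
$$\min\Big\{\frac1{d_{H[X']}(x)+1},\ \frac{1-\varepsilon/4}\Delta\Big\}.\tag{7.2}$$
*Then there is a random partial embedding $\Phi$ in the support of $p$ satisfying the following.*

(C1) *Each pair in $X\times V$ is safe for $\Phi$ with probability at least $\varepsilon/4$.*

(C2) *Each $v\in V'$ is covered by $\Phi$ with probability at least $1-2\eta$.*

(C3) *Every $B$-smooth $f$ satisfies $\mathbb P[|f(\Phi)-\mathbb Ef(\Phi)|\ge\eta n]\le2e^{-\sqrt\alpha\,n/B}$.*

*Proof.* Choose constants with $\alpha\ll\zeta\ll1/T\ll\sigma\ll\xi\ll\eta$. Write $p_x(W)=\sum_{v\in W}p(x,v)$.

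**Step 1. The process.** Fix weights $\mu:X\times V\to[0,1]$. For a set $S$ of pairs, let $Z_x(S)$ be the sum of $\mu(b)p(b)$ over the open pairs $b$ in row $x$. Start with $S=\varnothing$ and perform $Tn$ steps. In each step, *visit* a uniformly random row $x\in X$ and add at most one pair to $S$. An open pair $b$ in row $x$ is added with probability $\mu(b)p(b)/\max\{Z_x(S),\zeta\}$. Let $\Phi$ be the final set, which is a partial embedding.

**Claim 7.2.** *For every $\mu$, every $B$-smooth $f$ satisfies $\mathbb P[|f(\Phi)-\mathbb Ef(\Phi)|\ge\zeta n]\le2e^{-\sqrt\alpha\,n/B}$.*

*Proof of claim.* Let $r_b(S)\le3/(\zeta n^2)$ be the probability that one step adds $b$ to $S$. Put
$$Pf(S)=f(S)+\sum_br_b(S)\big(f(S\cup\{b\})-f(S)\big).$$
Let $S'=S\cup\{a\}$, and let $n_x(a)$ count the pairs in row $x$ blocked by $a$. Then $|Z_x(S')-Z_x(S)|\le3n_x(a)/n$. So for $b$ in row $x$,
$$|r_b(S')-r_b(S)|\le\frac9{\zeta^2n^2}\Big(\mathbf 1[a\text{ blocks }b]+\frac{n_x(a)}n\Big).$$

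Suppose that $f$ is $w$-Lipschitz. The difference $Pf(S')-Pf(S)$ is a convex combination of $f(S')-f(S)$ and the terms $f(S'\cup\{b\})-f(S\cup\{b\})$, plus
$$\sum_b\big(r_b(S')-r_b(S)\big)\big(f(S\cup\{b\})-f(S)\big).$$
Let $\bar w(b)$ be the average of $w$ over the row of $b$. It follows that $Pf$ is $w'$-Lipschitz, where
$$w'(a)=w(a)+\frac9{\zeta^2n^2}\sum_{b\text{ blocked by }a}\big(w(b)+\bar w(b)\big).$$
Passing from $w$ to $w'$ multiplies both the maximum and the sum by at most $1+54/(\zeta^2n)$. Hence, with $K=e^{54T/\zeta^2}$, each $P^jf$ with $j\le Tn$ is Lipschitz for a function with maximum at most $KB$ and sum at most $Kn^2$.

Let $S_j$ be the state after $j$ steps. The martingale $P^{Tn-j}f(S_j)$ has increments at most $2KB$ in absolute value. Each conditional variance is at most $\frac3{\zeta n^2}\cdot KB\cdot Kn^2$. Lemma 2.2 now gives the claim. $\square$

This proves (C3) for any choice of $\mu$.

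**Step 2. Choose the weights.** The probability $m_\mu(a)=\mathbb P[a\in\Phi]$ is continuous in $\mu$. Consider the map $\mu\mapsto\mu+(1-\eta)p-m_\mu$, with each coordinate truncated to $[0,1]$. By Brouwer's theorem it has a fixed point $\mu$, which we use from now on. Since $\mu(a)=0$ implies $m_\mu(a)=0$, we have
$$m_\mu(a)\le(1-\eta)p(a)\text{ for every }a,\text{ with equality unless }\mu(a)=1.\tag{7.3}$$
Together with (7.2), this gives (C1) by a union bound. It also shows that each vertex is uncovered with probability at least $\eta$.

For $\nu\in(0,1]$, put $A_x(\nu)=\{v:\mu(x,v)\ge\nu\}$. Consider the sets
$$W=\{v\in A_x(\nu):(x,v)\text{ is safe for }Q\},$$
where $Q$ is a set of at most $\Delta$ pairs. There are at most $e^{3\alpha n}$ choices for $(x,W)$. For each, $n/3$ times the $p_x$-weight of the uncovered part of $W$ is $1$-smooth. By Claim 7.2, with probability at least $1-\sigma$ all these choices satisfy
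$$p_x(\{v\in W:v\text{ is not covered by }\Phi\})\ge\eta\,p_x(W)-\eta\sigma/2.\tag{7.4}$$

**Claim 7.3.** *Every $x\in X'$ satisfies $p_x(A_x(\xi))\le\xi$.*

*Proof of claim.* Put $\tau=\eta\sigma^2/2$ and $d'=d_{H[X']}(x)$. We first show that if $\tau\nu\ge\zeta$, then
$$(1-\eta)\,p_x(A_x(\tau\nu))\ge p_x(A_x(\nu))-4\sigma.\tag{7.5}$$
Let $z=p_x(A_x(\nu))$; we may assume $z>4\sigma$. Extend the sequence of visits indefinitely. The number of neighbors of $x$ in $X'$ that are first visited before $x$ is uniform on $\{0,\dots,d'\}$. So it is at most $(z-\sigma)(d'+1)$ with probability at least $z-\sigma$.

In that case, (7.2) shows that at the first visit to $x$, the vertices $v\in A_x(\nu)$ with $(x,v)$ safe have weight at least $\sigma$. Row $x$ is visited within $Tn$ steps with probability at least $1-e^{-T}\ge1-\sigma$. By (7.4), with probability at least $z-3\sigma$ the first visit occurs within $Tn$ steps and at that moment $Z_x\ge\nu\eta\sigma/2$.

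This last event is determined before the pair is drawn. Conditional on it, a pair is certainly added, and its column lies outside $A_x(\tau\nu)$ with probability at most $\tau\nu/Z_x\le\sigma$. So $x$ is embedded in $A_x(\tau\nu)$ with probability at least $z-4\sigma$. Now (7.3) gives (7.5).

If $p_x(A_x(\nu))\ge\xi$, then (7.5) gives $p_x(A_x(\tau\nu))\ge(1+\eta/2)p_x(A_x(\nu))$. If the claim failed, we could start from $\nu=\xi$ and iterate until the weight exceeds $1$. The number of iterations depends only on $\xi$ and $\eta$, so they are all permitted, as $\zeta\ll\sigma$. This is a contradiction. $\square$

**Step 3. Every column is well covered.** Fix $v\in V'$, and let $J$ be the set of rows $x$ for which the inequality in (7.3) is strict at $(x,v)$. For $x\in J$ we have $\mu(x,v)=1$ and $p(x,v)>0$. Let $O_x$ be the event that $x$ is visited within $Tn$ steps and $(x,v)$ is open at the first visit. We split $O_x$ according to the value of $Z_x$ at that visit.

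- If $Z_x\ge2\xi$, then $x$ is embedded in $A_x(\xi)$ with conditional probability at least $1/2$. By (7.3) and Claim 7.3, this case has probability at most $2\xi$.
- If $Z_x<2\xi$ and $(x,v)$ is open, then $(x,v)$ is added with conditional probability at least $p(x,v)/(2\xi)$. By (7.3), this case also has probability at most $2\xi$.

Thus $\mathbb P[O_x]\le4\xi$.

Suppose that $|J|\ge\eta n/3$. The number of $x\in J$ with $(x,v)$ safe is $\omega_v$-Lipschitz, and hence $\Delta$-smooth by (7.1). Recall that $\Delta\le\alpha n/\log n$. By (C1) and Claim 7.2, this number is at least $\varepsilon|J|/8$ at the end with probability $1-o(1)$. So with probability at least $\eta/2$, this happens and $v$ is also uncovered.

If $(x,v)$ is safe and $v$ is uncovered at the end, then either $O_x$ holds or $x$ was never visited. Taking expectations gives
$$\eta\varepsilon|J|/16\le(4\xi+\sigma)|J|,$$
a contradiction. Hence $|J|<\eta n/3$, and $v$ is covered with probability at least $(1-\eta)(1-3|J|/n)\ge1-2\eta$. This proves (C2). $\square$

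## 8. Proof of Theorem 1.4

Choose $1/n\ll\alpha\ll\eta\ll\theta\ll\beta\ll\varepsilon$, and put $\gamma=\beta^3$ and $\rho=\varepsilon^2\gamma/64$. In this section $Q$ always denotes a set of at most $\Delta$ pairs. There are at most $e^{3\alpha n}$ choices of $(y,Q)$ with $y\in X$.

**Step 1. Embed a sparse set of absorbers.** Put $s=\lfloor\beta\Delta\rfloor+1$, and select each vertex of $H$ independently with probability $2\gamma$. Discard a selected vertex $x$ if $x$, or one of its neighbors, has at least $s$ selected neighbors other than $x$. The conditional probability of this is at most
$$(\Delta+1)\binom\Delta s(2\gamma)^s\le\frac{2s}\beta(2e\beta^2)^s\le\frac12.$$
So there is a set $X_0$ of $\gamma n$ vertices such that every vertex has at most $1+\beta\Delta$ neighbors in $X_0$, and every vertex of $X_0$ has at most $\beta\Delta$.

Embed the vertices of $X_0$ one at a time, each choosing a uniformly random open pair in its row. At most $2\beta n$ pairs of the row are unavailable. Let $\phi_0$ be the resulting map and $\Phi_0$ its set of pairs. Define
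$$I(y,Q)=\{x\in X_0:(y,\phi_0(x))\text{ is safe for }Q\}.$$

For fixed $v$, each step adds a pair $a$ with $\mathbb E\,\omega_v(a)\le2$. The expected number of pairs in $X_0\times\{v\}$ that conflict with $a$ is at most $2\beta$. At least $\varepsilon n$ pairs in row $y$ are safe for $Q$, so each $x\in X_0$ joins $I(y,Q)$ with conditional probability at least $\varepsilon/2$. By Lemma 2.3, we can fix $\Phi_0$ so that the following hold for all $v,y,Q$.

(D1) At most $4\gamma n$ pairs in column $v$ are unsafe for $\Phi_0$.

(D2) At most $4\beta\gamma n$ pairs in $X_0\times\{v\}$ are unsafe for $\Phi_0$.

(D3) $|I(y,Q)|\ge\varepsilon\gamma n/4$.

**Step 2. Choose the marginals.** Put $X'=X\setminus X_0$, $V'=V\setminus\phi_0(X_0)$ and $n'=(1-\gamma)n$. For $x\in X'$, let $s_x=|N_H(x)\cap X_0|$, and let $U_x$ be the set of $v\in V'$ with $(x,v)$ safe for $\Phi_0$. Then
$$|U_x|\ge n'-s_xD\ge\Delta D+2\varepsilon n/3\ge n/2.\tag{8.1}$$
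Put $c(x,v)=(1+\varepsilon/8)/|U_x|$ for $v\in U_x$, and $c(x,v)=0$ otherwise.

By the max-flow min-cut theorem, there is a doubly stochastic $p\le c$ on $X'\times V'$, provided that $c(A\times B)\ge|A|+|B|-n'$ for all $A\subseteq X'$ and $B\subseteq V'$. If $|A|\ge\beta n$, then (D1) gives
$$c(A\times B)\ge\frac{(1+\varepsilon/8)(|A|-4\gamma n)|B|}{n'}\ge\frac{|A||B|}{n'}\ge|A|+|B|-n'.$$
If $|A|<\beta n$, we may assume $|V'\setminus B|<\beta n$. Then each row has $c$-weight at least $(1+\varepsilon/8)(1-2\beta)\ge1$ on $B$, so $c(A\times B)\ge|A|$. Thus $p$ exists, and $p\le3/n$.

The pairs in row $x$ that conflict with a given pair have $p$-weight at most $(1+\varepsilon/8)D/|U_x|$. By (8.1), this is at most $(1-\varepsilon/4)/\Delta$. It is also at most $1/(\Delta-s_x+1)$, because
$$(1+\varepsilon/8)(\Delta-s_x+1)D+s_xD\le(1+\varepsilon/8)(\Delta+1)D\le n'.$$
As $d_{H[X']}(x)\le\Delta-s_x$, condition (7.2) holds.

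**Step 3. Embed almost all vertices.** Let $\Phi_1$ be given by Lemma 7.1. Then $\Phi_0\cup\Phi_1$ is a partial embedding. Let $Z$ be the set of vertices it does not cover, and put
$$K_v=\{x\in X_0:(x,v)\text{ is safe for }\Phi_1\},\qquad f_v(z)=\frac1n\sum_{x\in X}\omega_v(x,z).$$

**Claim 8.1.** *With positive probability, all of the following hold.*

(E1) *$|Z|\le3\eta n$, and $\sum_{z\in Z}f_v(z)\le3\eta n$ for every $v$.*

(E2) *$|K_v|\ge2\rho n$ for every $v$.*

(E3) *For every $(y,Q)$, all but $\theta n$ vertices $v$ satisfy $|K_v\cap I(y,Q)|\ge2\rho n$.*

*Proof of claim.* By (7.1), $f_v\le\Delta$ and $\sum_zf_v(z)\le n$. So the quantities in (E1) are $\Delta$-smooth, and by (C2) their expectations are at most $2\eta n$. The function $|K_v|$ is $\Delta$-smooth, with expectation at least $\varepsilon\gamma n/4$ by (C1). Hence (E1) and (E2) hold with high probability, by (C3).

Fix $I=I(y,Q)$. By (C1) and (D3), $\mathbb E|K_v\cap I|\ge4\rho n$. So $|K_v\cap I|<3\rho n$ has probability at most $n^{-2}$, by (C3). Therefore
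$$F=\frac1n\sum_v\max\{3\rho n-|K_v\cap I|,\,0\}$$
has expectation at most $1$. The function $F$ is $1$-smooth by the last inequality in (7.1). By (C3) and a union bound, with high probability $F\le2\eta n$ for all $(y,Q)$. Then at most $2\eta n/\rho\le\theta n$ vertices violate (E3). $\square$

Fix such a $\Phi_1$.

**Step 4. Absorb the remaining vertices.** Match the unembedded vertices of $H$ arbitrarily with the vertices of $Z$, and treat the matched pairs $(y,z)$ in turn. A *switch* for $(y,z)$ consists of distinct vertices $x,x'\in X_0$, neither moved before, such that $\{y,x,x'\}$ is independent in $H$ and the three pairs
$$(y,\phi_0(x)),\qquad(x,\phi_0(x')),\qquad(x',z)$$
are safe for the current partial embedding. Replacing $(x,\phi_0(x))$ and $(x',\phi_0(x'))$ by these three pairs gives a larger partial embedding. We apply a uniformly random switch at each step. Let $\Psi$ be the set of pairs added so far. We stop early if $\sum_{a\in\Psi}\omega_v(a)>\theta n$ for some $v$.

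Suppose we have not stopped, and let $Q$ consist of the current pairs in the rows of $N_H(y)$. First choose $x'\in K_z$ such that $\phi_0(x')$ is not exceptional in (E3) for $(y,Q)$. Then choose $x\in K_{\phi_0(x')}\cap I(y,Q)$.

In each of the two choices we start from at least $2\rho n$ candidates. We discard at most $\theta n$ because of (E3), at most $4\beta\gamma n$ because of conflicts with $\Phi_0$, and at most $\theta n$ because of conflicts with $\Psi$. We also discard at most $6\eta n$ that were moved before, and at most $2\Delta+1$ to ensure distinctness and independence. At least $\rho n$ candidates remain each time, so there are at least $\rho^2n^2$ switches.

Consequently, each value of $(x,x')$ has conditional probability at most $1/(\rho n)^2$. By (7.1), for fixed $v$ the three new pairs have conditional expected $\omega_v$-values at most $\rho^{-2}$, $\rho^{-2}$ and $\rho^{-2}f_v(z)$, respectively. By (E1), these expectations sum over the whole procedure to at most $9\eta n/\rho^2\le\theta n/2$.

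Each step contributes at most $3\Delta$. By Lemma 2.3, the probability of stopping early is at most $ne^{-\theta n/(18\Delta)}<1$. So some sequence of switches produces a partial embedding of size $n$. This is the required bijection $\phi$. $\square$
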